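\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mainagain}{Theorem \ref{main}}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\lat}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lcm}{lcm}

\title{From finite multiple tilings to lattice tilings\\ of bounded multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convex polytope $P$ $k$-tiles a region of $\RR^d$ if some family of its translates covers almost every point of the region exactly $k$ times. Gravin, Robins, and Shiryaev asked whether a convex polytope that $k$-tiles $\RR^d$ must $m$-tile $\RR^d$ with a lattice for some $m$. Chan proved this when the translation vectors lie in finitely many translated lattices, under a general position hypothesis. We prove a uniform and finite form of the statement, with no hypothesis on the translation vectors. There is a constant $M=M(d,k)$ such that, if $P$ $k$-tiles the bounded region $M(P-P)$, then $P$ $m$-tiles $\RR^d$ with a lattice for some $m\le M$. No such bound exists without convexity. We also show that if a proportion $1/n$ of the vectors of a multiple tiling lie in a translate of a lattice $\lat$, then $P$ multi-tiles with $q^{-1}\lat$, where $q=\lcm(1,\dots,C_dn)$. This is optimal up to the constant $C_d$.

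\smallskip
\noindent\textbf{Subclass:} 52C22
\end{abstract}

\section{Introduction}\label{intro}

Let $P\subset\RR^d$ be a convex polytope with non-empty interior, let $\Lambda$ be a locally finite multiset of vectors, and let $k$ be a positive integer. We say that $P$ \textbf{$k$-tiles} a region $\Omega\subseteq\RR^d$ with $\Lambda$ if almost every point of $\Omega$ lies in exactly $k$ of the translates $P+\lambda$, $\lambda\in\Lambda$. The translates may protrude from $\Omega$. If this holds for $\Omega=\RR^d$ and some $k$, we say that $P$ \textbf{multi-tiles} with $\Lambda$.

For $k=1$, the convex polytopes that tile space were characterized by Venkov \cite{Ven} and McMullen \cite{McM}. Their theorem shows that each of them also $1$-tiles space with a lattice. Less is known for larger $k$. Central symmetry of $P$ and of its facets is still necessary \cite{GRS}. Multi-tiling with a given lattice was characterized by Bolle \cite{Bol} in the plane and by Lev and Liu \cite{LL} in every dimension. The following counterpart of McMullen's theorem was put forward by Gravin, Robins, and Shiryaev.

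\begin{conjecture}[\cite{GRS}; see {\cite[Conjecture 1.1]{Chan}}]\label{conj}
A convex polytope that $k$-tiles $\RR^d$ also $m$-tiles $\RR^d$ with a lattice, for some $m$.
\end{conjecture}

Work on the conjecture has centered on \textbf{quasi-periodic sets}, that is, finite unions of translated lattices. Kolountzakis \cite{Kol} showed that $\Lambda$ is quasi-periodic when $d=2$, unless $P$ is a parallelogram. Gravin, Kolountzakis, Robins, and Shiryaev \cite{GKRS} showed the same when $d=3$, unless $P$ is a two-flat zonotope. In any dimension, Chan \cite[Theorem 1.2]{Chan} considered multisets $\Lambda$ contained in a quasi-periodic set, and proved that $P$ multi-tiles with each constituent lattice that meets $\Lambda$ and is in general position with respect to the others. Liu \cite{Liu} then proved the conjecture whenever $\Lambda$ is itself quasi-periodic. This gives the planar case, which was obtained independently by Q.~Yang (see \cite{Liu}).

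Conjecture \ref{conj} leaves out one feature of McMullen's theorem, since it allows $m$ to depend on $P$ in an arbitrary way. Our first result shows that $m$ can be bounded in terms of $d$ and $k$ alone. It assumes nothing about the structure of $\Lambda$, and it requires only a finite patch of tiles.

\begin{theorem}\label{main}
For all positive integers $d$ and $k$ there is a constant $M=M(d,k)$ with the following property. If a convex polytope $P\subset\RR^d$ $k$-tiles the bounded region $M(P-P)$ with a finite multiset, then $P$ $m$-tiles $\RR^d$ with a lattice for some $m\le M$.
\end{theorem}

\begin{corollary}\label{cor}
A convex polytope that $k$-tiles $\RR^d$ also $m$-tiles $\RR^d$ with a lattice for some $m\le M(d,k)$. \qed
\end{corollary}

Corollary \ref{cor} contains Conjecture \ref{conj}. Its uniformity is special to convex tiles: Example \ref{ex} shows that it fails for non-convex polytopes already when $d=k=1$. Our proof uses compactness and does not give a numerical value for $M$.

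Chan's theorem also identifies the lattice. By \cite[Example 1]{Chan}, the given lattice may fail to work once general position is dropped. Our second result shows that an explicit refinement works, provided that the lattice carries a positive proportion of $\Lambda$. We write $\BB(z,\rho)$ for the open ball with center $z$ and radius $\rho$.

\begin{theorem}\label{second}
For every $d$ there is an integer $C_d$ with the following property. Suppose that a convex polytope $P\subset\RR^d$ multi-tiles with $\Lambda$, and that
\[
\limsup_{\rho\to\infty}\frac{\#\big(\Lambda\cap(a+\lat)\cap\BB(0,\rho)\big)}{\#\big(\Lambda\cap\BB(0,\rho)\big)}\ge\frac1n
\]
for a lattice $\lat$, a vector $a$ and a positive integer $n$. Then $P$ multi-tiles with $q^{-1}\lat$, where $q=\lcm(1,2,\dots,C_dn)$.
\end{theorem}

If $\Lambda$ is contained in a union of $n$ translated lattices, then one of them satisfies the hypothesis. The number $q$ depends neither on $P$ nor on the multiplicity. Any number with this property is a multiple of $\lcm(1,\dots,n)$ (Example \ref{ex2}).

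Section \ref{defs} fixes notation. Section \ref{flags} contains a criterion for lattice tiling and a dilation theorem for polytopes. Theorem \ref{main} is proved in Section \ref{proofmain} and Theorem \ref{second} in Section \ref{proofsecond}. Section \ref{future} lists what remains open.

\section{Definitions and preliminaries}\label{defs}

Put $N=(2^d)!$, and let $\cN$ be the set of positive integers congruent to $1$ modulo $N$. Fix a non-principal ultrafilter $\cU$ on the positive integers. A statement holds \textbf{for most $i$} if it holds on a set in $\cU$. We write $T_t$ for translation of functions and measures by $t$, and $\delta_\Lambda$ for the counting measure of a multiset $\Lambda$.

A \textbf{layered space} $(E,V)$ is a real vector space $E$ with a seminorm $|\cdot|$, together with a subspace $V$ of dimension at most $d$ on which $|\cdot|$ is a Euclidean norm. We regard $E$ as the disjoint topological union of the cosets of $V$. Thus measures, distributions and vague limits on $E$ are defined one coset at a time. Balls and distances refer to the seminorm. The basic example is $E=V=\RR^d$; others will arise as limits in Section \ref{proofmain}.

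A positive measure $\nu$ on $E$ is \textbf{translation bounded} if, for each $\rho$, the masses of the balls of radius $\rho$ are bounded. These bounds pass to averages of translates of $\nu$ and to their vague limits. If such a measure is invariant under a subspace $U\subseteq V$, then its restriction to each coset $z+U$ is a multiple $g(z)$ of Lebesgue measure. The bounded function $g$ is the \textbf{$U$-density} of $\nu$. Lebesgue measure on a point is the unit mass.

A \textbf{chain} with direction $U\subseteq V$ is a signed measure
\[
\sigma=\sum_{j=1}^w\varepsilon_j[F_j],\qquad \varepsilon_j=\pm1,\quad w\le2^{d-\dim U}.
\]
Here $F_j$ is a convex polytope in a coset of $U$, and $[F_j]$ is the Lebesgue measure of that coset restricted to $F_j$. Its mass is denoted by $\vol F_j$, and is zero if $\dim F_j<\dim U$. The \textbf{dilates} of $\sigma$ are the chains $\sigma^{(n)}=\sum_j\varepsilon_j[nF_j]$.

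For every hyperplane $U'$ of $U$ choose a unit normal $u_{U'}\in U$. Put $\partial_{U'}[F]=[F^-]-[F^+]$, where $F^-$ and $F^+$ are the lowest and highest faces of $F$ in the direction $u_{U'}$, and extend linearly. Then $\partial_{U'}\sigma$ is a chain with direction $U'$. By the divergence theorem, the derivative of $\sigma$ along $v\in U$ is the finite sum $\sum_{U'}\langle v,u_{U'}\rangle\,\partial_{U'}\sigma$. If $\Lambda$ is locally finite, the measures $(\partial_{U'}\sigma)*\delta_\Lambda$ for different $U'$ are mutually singular. Therefore
\begin{equation}\label{boundary}
\sigma*\delta_\Lambda\text{ is $U$-invariant}\iff(\partial_{U'}\sigma)*\delta_\Lambda=0\text{ for every }U'.
\end{equation}
In that case $\sigma*\delta_\Lambda$ has constant \emph{integer} density on each coset of $U$.

The \textbf{mean} along $t\in E$ is $A_t=\lim_{i\to\cU}\frac1i\sum_{l=1}^iT_{lt}$. It acts on bounded functions by pointwise limits, and on translation bounded measures by vague limits. It is linear and positive, and it commutes with translations and with convolution by chains. Moreover $T_tA_t=A_t$, and $A_tg=g$ when $T_tg=g$. For a bounded function $g$ it follows that
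\begin{equation}\label{means}
(T_{t_1}-1)\cdots(T_{t_s}-1)g=0\quad\Longrightarrow\quad(1-A_{t_s})\cdots(1-A_{t_1})g=0.
\end{equation}
Indeed, $(1-A_{t_1})g$ is annihilated by the product of the other $s-1$ differences, and we can use induction. This is the familiar route to periodic decompositions of bounded functions, cf.\ \cite{LR}.

We also use a Vandermonde identity. In a commutative ring, let $f_n=\sum_{j=1}^wc_jx_j^n$, and write $\prod_{j\ge2}(Z-x_j^q)=\sum_le_lZ^l$. Then
\begin{equation}\label{vdm}
\sum_le_lf_{1+lq}=c_1x_1\prod_{j\ge2}(x_1^q-x_j^q).
\end{equation}

Finally, we need two classical theorems.
\begin{itemize}
\item \textbf{Mann's theorem} \cite{Mann}. Suppose that $\sum_{j=1}^wa_j\zeta_j=0$, where the $a_j$ are rational and the $\zeta_j$ are roots of unity, and that no proper non-empty subsum vanishes. Then the order of each ratio $\zeta_j/\zeta_l$ divides $w!$.
\item \textbf{Gallai's theorem}. If a real vector space is finitely colored and $S$ is a finite subset, then $z+RS$ is monochromatic for some vector $z$ and positive integer $R$. This follows from the Hales--Jewett theorem \cite{HJ}, on giving each word over the alphabet $S$ the color of the sum of its letters.
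\end{itemize}

\section{Flag measures and their dilates}\label{flags}

The \textbf{flag measures} of a convex polytope $P\subset\RR^d$ are the non-zero chains obtained from $[P]$ by applying one or more operators $\partial_{U'}$. After zero terms are discarded, each is a signed sum of distinct parallel faces of $P$. Every proper face occurs in some flag measure. Such objects were used to study multiple tilings in \cite{Kol,GRS,GKRS,LL}.

Our first lemma is a stable version of the sufficiency part of the criterion of Lev and Liu \cite[Theorem 1.1]{LL}. It asks that their Hadwiger functionals be small, rather than zero.

\begin{lemma}\label{criterion}
Let $\lat$ be a subgroup of $\RR^d$ whose non-zero vectors have length at least $c>0$, and let $W$ be its span. Suppose that every flag measure $\sigma$ of $P$ with direction $V\subseteq W$ satisfies
\[
|\sigma(z+V+\lat)|<\vol\big(V\cap\BB(0,c/2)\big)\qquad\text{for all }z\in\RR^d.
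\]
Then $W=\RR^d$, and $P$ multi-tiles with $\lat$.
\end{lemma}

\begin{proof}
We first show, by induction on $\dim V$, that $\sigma*\delta_\lat=0$ for all these flag measures. By \eqref{boundary} and the inductive hypothesis, $\sigma*\delta_\lat$ has constant integer density on each coset $z+V$. Its integral over a fundamental domain for $V\cap\lat$ in $z+V$ converges absolutely and equals $\sigma(z+V+\lat)$. The volume of the domain, which may be infinite, is at least $\vol(V\cap\BB(0,c/2))$. So the density is zero.

Suppose that $W\ne\RR^d$. A vertex of the projection of $P$ along $W$ gives a proper face $F=P\cap(z+W)$. Let $\sigma$ be a flag measure in which $F$ occurs. Its direction lies in $W$. Any face of $\sigma$ that meets $z+W$ is contained in $F$, and so equals $F$. Hence $\sigma*\delta_\lat$ restricts to $\pm[F]*\delta_\lat\neq0$ on $z+W$, a contradiction. Thus $W=\RR^d$, and $[P]*\delta_\lat$ has constant density by \eqref{boundary}.
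\end{proof}

In the next two lemmas, $E$ is a real vector space and
\begin{equation}\label{fn}
f_n=\sum_{j=1}^wa_jT_{nv_j},\qquad a_j\in\RR,\quad v_j\in E.
\end{equation}

\begin{lemma}\label{average}
Let $g\ge0$ be a bounded function with $f_ng=0$ for all $n\in\cN$, and suppose that $a_1\ne0$. Then $g\le N\sum_AAg$, where the sum is over at most $2^w$ operators $A$. Each $A$ is a composition of means and finite averages of translations, and satisfies $T_{v_j-v_1}A=A$ for some $j\ne1$.
\end{lemma}

\begin{proof}
Put $t_j=v_j-v_1$. By \eqref{vdm}, the product $\prod_{j\ge2}(T_{Nt_j}-1)$ annihilates $g$. Expanding \eqref{means} gives $g\le\sum A'g$, where $A'$ runs over $2^{w-1}-1$ non-empty products of the means $A_{Nt_j}$. If $A_{Nt_j}$ is the leftmost factor of $A'$, put $A=\frac1N\sum_{l=0}^{N-1}T_{lt_j}A'$. Then $T_{t_j}A=A$ and $A'g\le NAg$.
\end{proof}

Part (ii) of the next lemma is a form of the discrete dilation lemma \cite{Tij,KS,GT}. Its proof begins with the argument of Kari and Szabados \cite{KS}. Mann's theorem then makes the modulus independent of $h$, which is essential for us.

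\begin{lemma}\label{discrete}
\textnormal{(i)} If $g$ is bounded and $f_n^2g=0$ for all $n\in\cN$, then $f_ng=0$ for all $n\in\cN$.

\noindent\textnormal{(ii)} If $w\le2^d$, and $h$ is a bounded integer-valued function with $f_1h=0$, then $f_nh=0$ for all $n\in\cN$.
\end{lemma}

\begin{proof}
Fix $q\ge1$. A \emph{pattern} for a bounded complex function $g$ is a partition of $\{1,\dots,w\}$ into blocks, together with $q$-th roots of unity $\zeta_j$, such that $\zeta_j^{-1}T_{v_j}g$ depends only on the block of $j$. Let $\mathcal R$ be the complex algebra spanned by the translations, modulo the annihilator of $g$. For a block $J$, let $x_J\in\mathcal R$ be the common class of the operators $\zeta_j^{-1}T_{v_j}$, $j\in J$. In $\mathcal R$ we have
\begin{equation}\label{pattern}
f_n=\sum_J\Big(\sum_{j\in J}a_j\zeta_j^n\Big)x_J^n .
\end{equation}
Call the pattern \emph{balanced} if $\sum_{j\in J}a_j\zeta_j=0$ for every $J$.

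We claim that if $f_n^2g=0$ for all positive $n\equiv1\pmod q$, then $g$ is a finite sum of functions with balanced patterns. The partition into singletons is always a pattern, and we use induction on the number of blocks. Suppose that $g\ne0$ has an unbalanced pattern. The elements $f_{1+lq}$ are nilpotent in $\mathcal R$. By \eqref{vdm} and \eqref{pattern}, $g$ is therefore annihilated by a product $(T_{t_1}-1)\cdots(T_{t_s}-1)$, in which every $t_p$ has the form $q(v_j-v_l)$ with $j,l$ in different blocks. By \eqref{means},
\[
g=\sum_{p=1}^sA_{t_p}(1-A_{t_{p-1}})\cdots(1-A_{t_1})g .
\]
Each summand is invariant under some $q(v_j-v_l)$. Using polynomials in $T_{v_j-v_l}$, split it into eigenfunctions of $T_{v_j-v_l}$, whose eigenvalues are $q$-th roots of unity. The annihilator of each resulting function contains that of $g$. So this function satisfies the hypothesis of the claim, and it has a pattern in which the blocks of $j$ and $l$ are merged. The claim follows.

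Part (i) is now immediate from \eqref{pattern} and the claim with $q=N$.

For (ii), expand the $a_j$ in a basis of their $\QQ$-span. Since $h$ is integer-valued, we may treat the coordinates separately, and so assume that $a_j\in\ZZ$. Let $K=\max|h|\sum_j|a_j|$. For a prime $p$ we have $f_{pn}\equiv f_n^p\pmod p$ and $|f_{pn}h|\le K$. Thus $f_nh=0$ implies $f_{pn}h=0$ when $p>K$. Consequently $f_nh=0$ for all positive $n\equiv1\pmod{K!}$, and the claim applies with $q=K!$. Split each sum $\sum_{j\in J}a_j\zeta_j$ into minimal vanishing subsums. By Mann's theorem, $\zeta_j^N$ is constant on each subsum. Hence \eqref{pattern} vanishes for all $n\in\cN$.
\end{proof}

We can now dilate chains of every dimension.

\begin{theorem}\label{dilation}
Let $\sigma$ be a chain in a layered space, and let $\delta_\Lambda$ be translation bounded. If $\sigma*\delta_\Lambda=0$, then $\sigma^{(n)}*\delta_\Lambda=0$ for all $n\in\cN$.
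\end{theorem}

\begin{proof}
Let $\sigma=\sum_j\varepsilon_j[F_j]$ have direction $U$. We use induction on $r=\dim U$. By \eqref{boundary}, the inductive hypothesis applies to every $\partial_{U'}\sigma$. By \eqref{boundary} again, for $n\in\cN$ the measure $\sigma^{(n)}*\delta_\Lambda$ is $U$-invariant, with an integer density $h_n(z)$ on $z+U$. When $r=0$ this holds trivially.

Let $\nu$ be the vague limit along $\cU$ of the averages of $T_u\delta_\Lambda$ over $u\in U\cap\BB(0,i)$. It is $U$-invariant; let $g$ be its $U$-density. Define $f_n$ by \eqref{fn}, with $a_j=\varepsilon_j\vol F_j$ and $v_j\in F_j$. Averaging does not change $\sigma^{(n)}*\delta_\Lambda$, so
\[
\sigma^{(n)}*\delta_\Lambda=\sigma^{(n)}*\nu=n^rf_n\nu,\qquad h_n=n^rf_ng .
\]
In particular, $h_n$ is bounded. We have $f_1g=h_1=0$, and hence $f_1h_n=0$. Lemma \ref{discrete}(ii) gives $f_nh_n=0$. Thus $f_n^2g=0$ for all $n\in\cN$, and Lemma \ref{discrete}(i) gives $h_n=0$.
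\end{proof}

Applied to flag measures, the theorem shows that if $P$ multi-tiles with $\Lambda$, then so does $nP$ for every $n\in\cN$.

\section{Proof of Theorem \ref{main}}\label{proofmain}

Each flag measure will give us finitely many affine subspaces that the lattice should meet. Gallai's theorem will then allow us to find one lattice that meets all the relevant subspaces.

A \textbf{pair} $(U,t)$ in a seminormed space consists of a subspace $U$ and a vector $t\notin U$. A set $X$ is \textbf{thin modulo} $(U,t)$ if, for every $\rho$, the number of cosets of $U$ that lie in $X+U+\ZZ t$ and meet $\BB(z,\rho)$ is bounded independently of $z$. This property passes to subsets of $X$.

\begin{lemma}\label{thin}
Let $(E,V)$ be a layered space, let $\delta_\Lambda$ be translation bounded, and let $\sigma$ be a chain with direction $V$ such that $\sigma*\delta_\Lambda=0$. Then $\Lambda$ is covered by finitely many sets $X$, each of which comes with finitely many pairs $(U,t)$, $U\subseteq V$, such that:
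\begin{enumerate}
\item[\textnormal{(i)}] $X$ is thin modulo each of its pairs;
\item[\textnormal{(ii)}] $\sigma(z+H)=0$ for all $z\in E$, where $H$ is the group generated by $V$ and the vectors $t$ of these pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{stage} consists of a non-empty set $X\subseteq\Lambda$, a subspace $U\subseteq V$, a group $B\supseteq U$, and a $B$-invariant translation bounded measure $\nu$. We require that $\sigma^{(n)}*\nu=0$ for all $n\in\cN$, and that the $U$-density $g$ of $\nu$ be at least some $\eta>0$ on $X$.

At any stage, $X$ is thin modulo $(U,t)$ for every $t\in B\setminus U$. Indeed, each coset of $U$ in $X+B$ that meets $\BB(z,\rho)$ contributes at least a fixed positive amount to $\nu(\BB(z,\rho+1))$.

By Theorem \ref{dilation}, we may start from $X=\Lambda$, $U=B=\{0\}$ and $\nu=\delta_\Lambda$. We describe how to continue from a given stage, recording pairs along the way. At all times, $V+B$ will be the group generated by $V$ and the recorded vectors.

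Suppose first that there is a vector $b\in(B\cap V)\setminus U$. Replace $U$, $B$ and $\nu$ by
\[
U+\RR b,\qquad B+\RR b,\qquad\int_0^1T_{sb}\nu\,ds .
\]
The new density is at least $\eta/\dist(b,U)$ on $X$, so this is again a stage.

Now suppose that $B\cap V=U$. We use bars for images in $E/U$. Thus $\bar\sigma$ is the push-forward of $\sigma$. We write $\bar\nu$ for the measure obtained from $\nu$ by factoring out Lebesgue measure on $U$. Its atoms are given by $g$, and $\overline{\sigma^{(n)}}*\bar\nu=0$ for $n\in\cN$.

There is a product $D$, possibly empty, of derivatives along non-zero vectors of $\bar V$ such that
\[
D\bar\sigma=\sum_vp_v(\partial)\delta_{\bar v},
\]
where $v$ runs over the vertices of the polytopes of $\sigma$, and the $p_v$ are polynomials. To see this, consider the image of the volume measure of one polytope, of any dimension. If the polytope lies in a coset of $U$, the image is a point mass. Otherwise differentiate along a vector outside $U$ that is parallel to the polytope. This replaces the polytope by a linear combination of its facets, and we use induction on dimension.

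Divide the vertices into classes $C$ modulo $B$. Choose $v_C\in C$, and put $p_C=\sum_{v\in C}p_v$. There are two cases.

\emph{Case 1: every $p_C$ is zero.} Let $H=V+B$, so that $\bar H=\bar V\oplus\bar B$. Restrict $\bar\sigma$ to a coset $\bar z+\bar H$, and project it along $\bar B$ to $\bar z+\bar V$. The resulting measure has compact support and is annihilated by $D$, so it is zero. Its total mass is $\sigma(z+H)$. Thus (ii) holds, and we stop.

\emph{Case 2: some $p_C$ is non-zero.} By scaling, $D\overline{\sigma^{(n)}}$ is a positive multiple of $\sum_vp_v(n\partial)\delta_{n\bar v}$. Since $\nu$ is $B$-invariant,
\[
\sum_Cp_C(n\partial)\,T_{n\bar v_C}\bar\nu=0\qquad(n\in\cN).
\]
Choose coordinates $y$ on $\bar V$. Let $y^\alpha$ be a monomial of largest total degree among those occurring in the polynomials $p_C$, and let $a_C$ be its coefficient in $p_C$. Take a test function $\varphi$ that equals $y^\alpha$ near $0$. Apply the last equation to $\epsilon^{|\alpha|}\varphi((\cdot-\bar z)/\epsilon)$, and let $\epsilon\to0$. Terms of order less than $|\alpha|$ tend to zero. In the terms of order $|\alpha|$, only the atoms at $\bar z$ survive. We obtain
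\[
\sum_Ca_CT_{nv_C}g=0\qquad(n\in\cN).
\]
By Lemma \ref{average}, $X$ is covered by finitely many sets $X_A$ on which $Ag$ is bounded below by a positive constant. For each $A$ there is a vector $t=v_C-v_{C'}\notin B$ with $T_tA=A$. The mass of a compact set cannot decrease in a vague limit of positive measures, so the $U$-density of $A\nu$ is at least $Ag$. Hence $(X_A,U,B+\ZZ t,A\nu)$ is a stage whenever $X_A\neq\emptyset$. We record the pair $(U,t)$ for $X_A$, and continue from each of these stages.

Every step increases $\dim U$ or decreases the number of classes of vertices, and neither quantity ever moves in the other direction. So the process ends with finitely many sets, each in Case 1.
\end{proof}

The next lemma provides a linear substitute for the derivative of an arbitrary map on $\ZZ^r$.

\begin{lemma}\label{derivative}
Let $h_1,\dots,h_p\in\ZZ^r$. There are finitely supported functions $\theta:\ZZ^r\to\QQ^r$ and $a_1,\dots,a_p:\ZZ^r\to\QQ$, with $\sum_na_l(n)=1$ for every $l$, such that every map $\Phi$ from $\ZZ^r$ to a $\QQ$-vector space satisfies
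\[
\sum_n\langle\theta(n),h_l\rangle\,\Phi(n)=\sum_na_l(n)\big(\Phi(n+h_l)-\Phi(n)\big)\qquad(1\le l\le p).
\]
\end{lemma}

\begin{proof}
Identify finitely supported functions with elements of $\mathcal R=\QQ[z_1^{\pm1},\dots,z_r^{\pm1}]$. We need a solution of the homogeneous linear system
\[
\langle\theta,h_l\rangle=(z^{h_l}-1)\,a_l\qquad(1\le l\le p)
\]
with $a_l(1,\dots,1)=1$ for all $l$. Over the completion $\widehat{\mathcal R}=\QQ[[z_1-1,\dots,z_r-1]]$, such a solution is
\[
\theta=(\log z_1,\dots,\log z_r),\qquad a_l=\sum_{j\ge0}\frac{(1-z^{h_l})^j}{j+1}.
\]
The completion is flat over $\mathcal R$ \cite[Proposition 10.14]{AM}. So this solution is a finite $\widehat{\mathcal R}$-linear combination of solutions over $\mathcal R$. Replace each coefficient in the combination by its constant term. This gives a solution over $\mathcal R$ with the same values at $(1,\dots,1)$.
\end{proof}

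We are ready for the main result.

\begin{mainagain}
For all positive integers $d$ and $k$ there is a constant $M=M(d,k)$ with the following property. If a convex polytope $P\subset\RR^d$ $k$-tiles the bounded region $M(P-P)$ with a finite multiset, then $P$ $m$-tiles $\RR^d$ with a lattice for some $m\le M$.
\end{mainagain}

\begin{proof}
\emph{Step 1: a sequence of counterexamples.} Suppose that the theorem fails for $d$ and $k$. By John's theorem \cite{John}, every convex body has an affine image that contains $\BB(0,1/d)$ and lies in the closed unit ball. The statement is affinely invariant, so there are polytopes $P_i$ in this position and finite multisets $\Lambda_i$ such that:
\begin{itemize}
\item $P_i$ $k$-tiles $\BB(0,i)$ with $\Lambda_i$;
\item $P_i$ has no lattice tiling of multiplicity at most $i$.
\end{itemize}
Every point of $\BB(0,i)$ is within distance $1$ of $\Lambda_i$. Comparing volumes gives
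\begin{equation}\label{count}
\#\{\lambda\in\Lambda_i:|\lambda-z|\le\rho\}\le k\,d^d(\rho+1)^d\qquad\text{if }|z|+\rho+1\le i.
\end{equation}

The number of faces of $P_i$ is bounded. Indeed, let $i\ge4$, and let $Q$ be a tile containing the origin. The covering multiplicity does not change when we cross a facet $F$ of $Q$ at a generic point. So some tile $Q'$ lies on the other side of the hyperplane of $F$ and meets $F$ in a set of dimension $d-1$. The tile $Q'$ determines $F$, and its translation vector has length at most $3$. By \eqref{count}, $P_i$ has at most $k(4d)^d$ facets.

For most $i$, we can therefore list the flag measures of $P_i$ as the $i$-th terms of finitely many sequences
\begin{equation}\label{seq}
\sigma_i=\sum_{j=1}^w\varepsilon_j[F_{j,i}],\qquad\text{with directions }V_i.
\end{equation}
Along each sequence we may assume that $w$, the signs $\varepsilon_j$, the dimension of $V_i$ and the number of vertices of each $F_{j,i}$ are constant.

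\medskip
\emph{Step 2: passing to the limit.} An ordinary limit would forget which small vectors are exactly zero. We use instead the real vector space $\Gamma$ of bounded sequences in $\RR^d$, where two sequences are identified if they agree for most $i$. For $x=(x_i)\in\Gamma$, put $\st x=\lim_{i\to\cU}x_i$ and $|x|=|\st x|$. For a sequence of subspaces $V_i\subseteq\RR^d$, let $\langle V_i\rangle\subseteq\Gamma$ consist of those $x$ with $x_i\in V_i$ for most $i$.

List each $\Lambda_i$ in order of increasing length. For each $n$, the $n$-th terms of these lists define an element of $\Gamma$. Let $\Lambda$ be the multiset of all these elements. By Step 1, the balls of any given radius in $\Gamma$ contain boundedly many points of $\Lambda$, and every point of $\Gamma$ is within distance $1$ of $\Lambda$.

Consider one of the sequences \eqref{seq}. Put
\[
Z=\langle V_i\rangle\cap\ker(\st),\qquad E=\Gamma/Z,\qquad V=\langle V_i\rangle/Z.
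\]
Then $(E,V)$ is a layered space, and $\dim V=\dim V_i$. We also write $\Lambda$ for its image in $E$, with multiplicities. The sequences of vertices of $F_{j,i}$ give finitely many points in one coset of $V$. Let $F_j$ be their convex hull. Then $\vol F_j=\lim_{i\to\cU}\vol F_{j,i}$.

The chain $\sigma=\sum_j\varepsilon_j[F_j]$ satisfies $\sigma*\delta_\Lambda=0$. To see this, note that the argument for \eqref{boundary} is local, so $\sigma_i*\delta_{\Lambda_i}$ vanishes on $\BB(0,i)$. Fix $z=(z_i)\in\Gamma$, and use orthonormal bases of the spaces $V_i$ to identify $z_i+V_i$ with $z+V$. For $\lambda=(\lambda_i)\in\Lambda$, the polytope $F_j+\lambda$ lies in $z+V$ exactly when $F_{j,i}+\lambda_i$ lies in $z_i+V_i$ for most $i$. In that case the indicator functions converge in $L^1$ along $\cU$. By \eqref{count}, only a fixed finite set of terms can contribute on a given bounded set. So $\sigma*\delta_\Lambda$ vanishes on $z+V$.

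Apply Lemma \ref{thin} to $\sigma$. Pull the resulting sets $X$ and subspaces $U$ back to $\Gamma$, and lift the vectors $t$. Thinness is preserved, and now $U\subseteq\langle V_i\rangle$. Do this for every sequence \eqref{seq}, and take a common refinement. We obtain a partition of the points of $\Lambda$ into finitely many non-empty classes $X$. Each class is thin modulo every member of a finite set $\Pi_X$ of pairs in $\Gamma$. For every sequence \eqref{seq}, $\Pi_X$ contains pairs with $U\subseteq\langle V_i\rangle$ whose images satisfy Lemma \ref{thin}(ii).

\medskip
\emph{Step 3: rounding to one class.} Let $(U,t)\in\Pi_X$. Then $\dist(t,U)>0$, since otherwise all the cosets $x+nt+U$, $n\in\ZZ$, would meet $\BB(x,1)$ for $x\in X$. In Steps 3 and 4 we replace $t$ by a positive integer multiple, so that $\dist(t,U)>2$.

Form a graph on the cosets of $U+\ZZ t$ that meet $X$, by joining two cosets when their distance is at most $2+|t|$. By thinness, this graph has bounded degree, so it has a proper coloring with finitely many colors. Refine the partition according to all these colorings, keeping the pairs. Then, for $x,x'\in X$ and $(U,t)\in\Pi_X$,
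\begin{equation}\label{sep}
\dist(x-x',U+\ZZ t)\le2+|t|\quad\Longrightarrow\quad x-x'\in U+\ZZ t .
\end{equation}

Choose $\psi:\Gamma\to\Lambda$ with $|\psi(x)-x|\le1$, and color $x$ by the class of $\psi(x)$. By Gallai's theorem, every finite $S\subset\Gamma$ has a monochromatic copy $z+RS$. One class $X$ serves for every $S$; otherwise we could take the union of one counterexample for each class. Fix this class, and write $\Pi=\Pi_X$.

Given $S$, choose such a copy and put $\phi(x)=R^{-1}\psi(z+Rx)$. For $x,y\in S$, the vector $R(\phi(y)-\phi(x))$ lies in $X-X$ and is within distance $2$ of $R(y-x)$. By \eqref{sep} and the inequality $\dist(t,U)>2$, the following hold for $x,y\in S$ and $(U,t)\in\Pi$:
\begin{enumerate}
\item[(a)] if $y-x\in t+U$, then $\phi(y)-\phi(x)\in t+U$;
\item[(b)] if $\st(y-x)\in\RR\st t$, then $\phi(y)-\phi(x)\in U+\QQ t$.
\end{enumerate}

Choose a maximal sequence of pairs $(U_1,b_1),\dots,(U_s,b_s)$ in $\Pi$ such that $\st b_1,\dots,\st b_s$ are linearly independent and $U_j\subseteq W_{j-1}$ for every $j$, where
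\[
W_0=\{0\},\qquad W_j=\big\langle\operatorname{span}(b_{1,i},\dots,b_{j,i})\big\rangle .
\]
For the moment we allow $s=0$. By linear independence, $\st W_j$ is spanned by $\st b_1,\dots,\st b_j$. We can require one more property of $\phi$ on $S$:
\begin{enumerate}
\item[(c)] if $1\le j\le s$ and $\st(y-x)\in\st W_j$, then $\phi(y)-\phi(x)\in W_{j-1}+\QQ b_j$.
\end{enumerate}
Indeed, join $x$ to $y$ by $j$ steps whose images under $\st$ are multiples of $\st b_1,\dots,\st b_j$. Add all such intermediate points to $S$ before choosing $\phi$, and apply (b) to each step.

Let $\Pi'=\{(U,t)\in\Pi:U\subseteq W_s\}$. For $(U,t)\in\Pi'$, maximality gives $0\ne\st t\in\st W_s$. Applying (a) and (c) with $x=0$ and $y=t$, we find that
\begin{equation}\label{inW}
t\in W_s\qquad\text{for all }(U,t)\in\Pi'.
\end{equation}

\medskip
\emph{Step 4: making the rounding linear.} We claim that for $j=s,s-1,\dots,0$ there is a $\QQ$-subspace $Y_j\subset\Gamma$ with $\dim_\QQ Y_j\le s-j$ such that
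\begin{equation}\label{level}
t\in Y_j+W_j+U\qquad\text{for all }(U,t)\in\Pi'.
\end{equation}
By \eqref{inW} we can take $Y_s=\{0\}$. Suppose that $Y_j$ has been found, with $j\ge1$, and put $r=s-j$. Clearing denominators, choose an additive map $\ell:\ZZ^r\to Y_j$ such that for each $\pi=(U,t)\in\Pi'$ there are $h_\pi\in\ZZ^r$ and $e_\pi\in W_j$ with
\[
\ell(h_\pi)+e_\pi\in t+U.
\]
Apply Lemma \ref{derivative} to the vectors $h_\pi$, obtaining $\theta$ and $a_\pi$. Choose $\phi$ as in Step 3 for the set $S$ of all points
\[
\ell(n),\qquad\ell(n+h_\pi),\qquad\ell(n+h_\pi)+e_\pi\qquad(\pi\in\Pi',\ a_\pi(n)\ne0).
\]
Apply (a) to the first and third of these points, and (c) to the second and third. This gives
\[
\phi(\ell(n+h_\pi))-\phi(\ell(n))\in t+U+W_{j-1}+\QQ b_j\qquad\text{whenever }a_\pi(n)\ne0.
\]
The map $\ell'(h)=\sum_n\langle\theta(n),h\rangle\,\phi(\ell(n))$ is linear on $\QQ^r$. Since $\sum_na_\pi(n)=1$, Lemma \ref{derivative} shows that
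\[
\ell'(h_\pi)\in t+U+W_{j-1}+\QQ b_j .
\]
So $Y_{j-1}=\ell'(\QQ^r)+\QQ b_j$ satisfies \eqref{level}, and the claim is proved.

\medskip
\emph{Step 5: the lattice.} By \eqref{level}, $Y_0$ contains a vector $y_j\in b_j+U_j\subseteq b_j+W_{j-1}$ for each $j\le s$. The vectors $\st y_j$ are linearly independent over $\RR$. Since $\dim_\QQ Y_0\le s$, the vectors $y_j$ form a basis of $Y_0$. Statement \eqref{level} is unaffected by rational scaling of $t$, so we may return to the original vectors of Step 2. For a suitable positive integer $q$, the group $\lat=q^{-1}(\ZZ y_1+\dots+\ZZ y_s)$ then satisfies
\begin{equation}\label{inL}
t\in\lat+U\qquad\text{for all }(U,t)\in\Pi'.
\end{equation}
Let $\lat_i\subset\RR^d$ be generated by the vectors $q^{-1}y_{j,i}$. These vectors converge along $\cU$ to a linearly independent family. So there is $c>0$ such that, for most $i$, all non-zero vectors of $\lat_i$ have length at least $c$. Also $\langle\operatorname{span}\lat_i\rangle=W_s$.

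Consider a sequence \eqref{seq} with $V_i\subseteq\operatorname{span}\lat_i$ for most $i$. Its pairs lie in $\Pi'$. By \eqref{inL}, its group $H$ from Lemma \ref{thin} lies in the image of $\langle V_i\rangle+\lat$. Divide the indices $j$ into blocks according to the coset of $H$ that contains $F_j$. For most $i$, the faces $F_{j,i}$ from one block lie in one coset of $V_i+\lat_i$. By Lemma \ref{thin}(ii), the sum of $\varepsilon_j\vol F_{j,i}$ over each block tends to zero along $\cU$. Therefore
\[
\lim_{i\to\cU}\ \sup_{z\in\RR^d}\big|\sigma_i(z+V_i+\lat_i)\big|=0 .
\]
Every other sequence \eqref{seq} has $V_i\not\subseteq\operatorname{span}\lat_i$ for most $i$. There are finitely many sequences, so Lemma \ref{criterion} applies to $P_i$ and $\lat_i$ for most $i$. For these $i$, the group $\lat_i$ is a lattice, and $P_i$ multi-tiles with it. The multiplicity is
\[
\vol P_i/\det\lat_i\le(2/c)^d .
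\]
Taking such an $i$ larger than $(2/c)^d$ contradicts the choice of $P_i$.
\end{proof}

The following example shows that convexity cannot be omitted from Theorem \ref{main} or from Corollary \ref{cor}.

\begin{example}\label{ex}
Let $S_n=\{\sum_{j=0}^{n-1}\epsilon_j4^j:\epsilon_j\in\{0,1\}\}$. The union of intervals $\Omega_n=[0,1]+2S_n$ has measure $2^n$, and it $1$-tiles $\RR$ with $S_n+4^n\ZZ$. Suppose that it $m$-tiles $\RR$ with a lattice $\xi^{-1}\ZZ$, where $\xi>0$. Then $\xi=m/2^n$, and the Fourier transform of $\mathbf 1_{\Omega_n}$ vanishes at all non-zero multiples of $\xi$. This transform has no zero in $\frac12+\ZZ$. So $\xi$ is an integer, and $m\ge2^n$.
\end{example}

\section{Tiling with a refinement of a given lattice}\label{proofsecond}

We now prove Theorem \ref{second}, with $C_d=(2^{2^d}N)^{2^d}$. The proof starts by averaging $\Lambda$ modulo the lattice, as in \cite[Lemma 4.1]{Chan}.

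\begin{proof}[Proof of Theorem \ref{second}]
Project the normalized counting measures of $\Lambda\cap\BB(0,\rho)$ to the torus $\RR^d/\lat$. Along a suitable sequence $\rho\to\infty$, they converge to a probability measure $\nu$ that has an atom of mass at least $1/n$ at $a+\lat$.

Let $\sigma=\sum_j\varepsilon_j[F_j]$ be a flag measure of $P$ with direction $V$, and let $l\in\cN$. As in \eqref{count}, $\delta_\Lambda$ is translation bounded. By \eqref{boundary} and Theorem \ref{dilation}, we have $\sigma^{(l)}*\delta_\Lambda=0$. Hence $\sigma^{(l)}*\delta_{\Lambda\cap\BB(0,\rho)}$ has total variation $O(\rho^{d-1})$, while $\#(\Lambda\cap\BB(0,\rho))$ has order $\rho^d$. It follows that $\sigma^{(l)}*\nu=0$ on the torus.

Put $H=V+\lat$ and $g(z)=\nu((z+H)/\lat)$. Let $a_j=\varepsilon_j\vol F_j$ and $v_j\in F_j$. Evaluating $\sigma^{(l)}*\nu$ on cosets of $H$, and using that $\nu$ has total mass $1$, we get
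\begin{equation}\label{torus}
\sum_ja_jT_{lv_j}g=0\quad(l\in\cN),\qquad\sum_{z\in\RR^d/H}g(z)\le1 .
\end{equation}
Also $g(a)\ge1/n$. Both properties in \eqref{torus} are preserved by means and by finite averages of translations.

Start with $B=H$, so that $g$ is $B$-invariant. Suppose that $\sigma(z+B)\neq0$ for some $z$. Combine the terms of \eqref{torus} whose points $v_j$ are congruent modulo $B$, and apply Lemma \ref{average}. We obtain an operator $A$ and a difference $t=v_j-v_{j'}\notin B$ such that $Ag$ is invariant under $B+\ZZ t$ and
\[
Ag(a)\ge g(a)/(2^{2^d}N).
\]
Replace $g$ by $Ag$ and $B$ by $B+\ZZ t$. This lowers the number of classes of the points $v_j$ modulo $B$.

After fewer than $2^d$ such steps we have $\sigma(z+B)=0$ for all $z$, and $g\ge1/(C_dn)$ on $a+B$. By \eqref{torus}, the group $B/H$ has order at most $C_dn$. This order divides $q$, so $B\subseteq V+q^{-1}\lat$. Hence $\sigma(z+V+q^{-1}\lat)=0$ for all $z$. This holds for every flag measure, and Lemma \ref{criterion} completes the proof.
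\end{proof}

The growth of $q$ in Theorem \ref{second} cannot be improved, apart from the constant $C_d$.

\begin{example}\label{ex2}
For $1\le j\le n$, the box $[0,1/j]\times[0,1]^{d-1}$ $1$-tiles $\RR^d$ with a union of $j$ translates of $\ZZ^d$. It multi-tiles with $q^{-1}\ZZ^d$ only if $j$ divides $q$. So any integer $q$ that works for all $P$ and $\Lambda$ in Theorem \ref{second} is a multiple of $\lcm(1,\dots,n)$. For fixed $d$, the least such $q$ is therefore $e^{\Theta(n)}$.
\end{example}

\section{Future research}\label{future}

Theorem \ref{main} leaves two natural questions unanswered. The first concerns the size of the bound, for which we have no explicit estimate.

\begin{problem}
For fixed $d$, can the bound on $m$ in Corollary \ref{cor} be taken to be polynomial in $k$?
\end{problem}

The second asks whether a large patch forces a tiling of space at the same multiplicity, if we no longer insist on a lattice.

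\begin{problem}
Is there a constant $R(d,k)$ such that every convex polytope $P\subset\RR^d$ that $k$-tiles $R(d,k)(P-P)$ also $k$-tiles $\RR^d$?
\end{problem}

\end{document}
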